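\documentclass[a4paper,11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Isomorphism of unit disk graphs and related intersection graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that isomorphism of unit disk graphs can be tested in polynomial time, without a geometric representation. The same algorithm works for the intersection graphs of translates of any compact convex set in the plane. In contrast, the problem is GI-complete for disk graphs and for unit ball graphs in three dimensions.
\end{abstract}

\section{Introduction}

An \emph{isomorphism} between two graphs is a bijection between their vertex sets that preserves adjacency and nonadjacency. Its existence can be decided in quasipolynomial time~\cite{Babai}. On a given class of graphs one hopes either to find a polynomial algorithm, or to show that the problem is \emph{GI-complete}, that is, polynomially equivalent to the general problem. See~\cite{Uehara} for a survey of this question for geometric classes.

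We settle the question for the intersection graphs of disks and balls. Our main result is a polynomial-time isomorphism algorithm for unit disk graphs, a problem that was left open by Clark, Colbourn and Johnson in 1990~\cite{CCJ} (see also~\cite{Neuen}). We also show that the problem becomes GI-complete if the radii may vary or if the dimension is raised.

The classes are defined as follows. The vertices of an \emph{intersection graph} are sets, and two of them are adjacent when they have a common point. Closed disks in the plane give the \emph{disk graphs}, and closed disks of equal radius give the \emph{unit disk graphs}. Closed balls of equal radius in $\mathbb{R}^3$ give the \emph{unit ball graphs}. A \emph{translate graph} is an intersection graph of translates of a compact convex set in the plane, where the set may depend on the graph. Unit disk graphs are translate graphs, and so are the \emph{unit square graphs}, which come from axis-parallel unit squares. Our algorithm handles all translate graphs, and it is given neither the translates nor their shape. Its running time is a polynomial of very large degree, which we have not tried to reduce.

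In one dimension the problem is well understood. Lueker and Booth~\cite{LB} gave a linear-time algorithm for interval graphs. Curtis et al.~\cite{Curtis} gave one for matrices with the circular-ones property, and derived algorithms for several classes of circular-arc graphs. Krawczyk~\cite{Krawczyk} has since given an algorithm for all circular-arc graphs. These algorithms build a tree that describes the possible models of the input. This approach is not available for unit disk graphs, since it is NP-hard even to decide whether a model exists~\cite{BK}. The closest earlier result is Neuen's polynomial algorithm for unit square graphs~\cite{Neuen}. It depends on restrictions that squares impose on neighborhoods and that disks do not.

From Neuen we take the plan of finding a partition of the vertices whose classes can only be permuted by a tractable group, and leaving the rest to a refinement algorithm. We obtain the partition differently, by projecting onto eigenspaces of bounded dimension, a device of Babai, Grigoryev and Mount~\cite{BGM}. When no such projection splits a class, the partition is quasirandom. The main work is to show that the Weisfeiler--Leman algorithm then determines a translate graph up to isomorphism. Geometry is used only in this proof, and not in the algorithm.

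Section~\ref{sect:prelim} reviews the Weisfeiler--Leman algorithm and the group theory that we need. In Section~\ref{sect:monotone}, we consider colored graphs whose adjacency blocks can be ordered to avoid a $2\times2$ permutation matrix, and show that the Weisfeiler--Leman algorithm identifies them.

In Section~\ref{sect:reduction}, we give the reduction to quasirandom colorings, which applies to arbitrary graphs.

In Section~\ref{sect:cycles}, we study induced four-cycles in translate graphs. We use them in Section~\ref{sect:translate} to decompose a quasirandom translate graph into graphs of the kind treated in Section~\ref{sect:monotone}. This proves the main result, Theorem~\ref{thm:main}.

Section~\ref{sect:hard} contains the two GI-completeness proofs.

\section{Preliminaries}\label{sect:prelim}

Graphs are finite and simple, $n$ is the number of vertices, and $u\sim v$ means that $u$ and $v$ are adjacent. Vertices have colors, which isomorphisms must preserve. A \emph{class} is a color class. A \emph{clique} need not be maximal.

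For vertex sets $X$ and $Y$, let $A_{XY}$ be the $X\times Y$ matrix that has a 1 in position $(x,y)$ if $x\sim y$ or $x=y$, and a 0 otherwise. Its \emph{density} is the fraction of its entries that are 1. To \emph{flip} a pair of classes $X,Y$ is to exchange the edges and nonedges between them; we allow $X=Y$. We write $J$ for an all-ones matrix and $\|M\|_2$ for the spectral norm of $M$.

\subsection{The Weisfeiler--Leman algorithm}

The (two-dimensional) Weisfeiler--Leman algorithm colors the ordered pairs of vertices. Initially, $c(u,v)$ records the colors of $u$ and $v$ and whether they are equal, adjacent or neither. Each round appends to $c(u,v)$ the multiset of the pairs $(c(u,w),c(w,v))$ over all vertices $w$. The partition into colors stops changing in fewer than $n^2$ rounds. The final colors of the pairs $(v,v)$ partition the vertices into \emph{fibers}. A graph is \emph{stable} if its classes are its fibers. Two graphs are \emph{equivalent} if each color occurs equally often in both after $n^2$ rounds. A graph is \emph{identified} if it is isomorphic to every graph that is equivalent to it.

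We use the standard description of these notions by first-order logic with three variables and counting quantifiers~\cite{CFI}. Two graphs are equivalent exactly when they satisfy the same sentences, and two vertices lie in the same fiber exactly when they satisfy the same formulas. A unary or binary relation given by a formula is \emph{definable}. For fixed $n$, definable relations are closed under Boolean operations, composition and transitive closure. A definable property of one vertex holds throughout its fiber. In particular, the parts of a definable partition of a fiber have equal sizes.

\begin{lemma}\label{lem:WL}
A graph $G$ is identified if any of the following holds.
\begin{enumerate}
\item[(a)] It is identified after it is colored by its fibers.
\item[(b)] It is identified after some pairs of classes are flipped.
\item[(c)] Each of its components is identified.
\item[(d)] There is a definable equivalence relation on $V(G)$ with exactly two parts, and $G$ is identified after its coloring is refined by these parts.
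\end{enumerate}
\end{lemma}

\begin{proof}
The operations in (a) and (b) are given by formulas and can be undone, so they preserve both equivalence and nonisomorphism.

For (c) and (d), we use the bijective game with three pairs of pebbles~\cite{Hella}. In each round Spoiler lifts a pair, Duplicator chooses a bijection, and Spoiler puts the pair on a vertex and its image. If $G'$ is equivalent to $G$, then Duplicator can ensure that the pebbled tuples always satisfy the same formulas. Conversely, two graphs are equivalent if she can maintain a partial isomorphism.

There is a bijection $v\mapsto v'$ from $G$ to $G'$ such that $v$ and $v'$ satisfy the same formulas. Start with all pebbles on $v$ and $v'$. Two pairs remain on the board in each round. Therefore, as long as Spoiler stays in the component of $v$, Duplicator's bijections map it onto the component of $v'$. These components are thus equivalent. It follows that the components of $G$ and $G'$ can be matched in equivalent pairs, which gives (c). In (d), wherever the remaining pebbles are, her bijections map the part of $v$ onto the part of $v'$. The graphs therefore remain equivalent when these parts are marked.
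\end{proof}

Flips and components are used in a similar way in~\cite{GN}.

\subsection{Permutation groups}

Let $\Gamma_d$ be the family of finite groups whose nonabelian composition factors embed in the symmetric group $S_d$. It is closed under subgroups, quotients and extensions. A \emph{$\Gamma_d$-coset} from $\Omega$ to $\Omega'$ is either empty or a set $\theta\Gamma$, where $\theta:\Omega\to\Omega'$ is a bijection and $\Gamma\in\Gamma_d$ is a permutation group on $\Omega$. It is given by $\theta$ and generators of $\Gamma$.

\begin{theorem}[Miller~\cite{Miller}]\label{thm:miller}
Fix $d$. Given a $\Gamma_d$-coset from $\Omega$ to $\Omega'$ and families $\mathcal E$ and $\mathcal E'$ of nonempty subsets of $\Omega$ and $\Omega'$, the subcoset of bijections that map $\mathcal E$ onto $\mathcal E'$ can be found in polynomial time.
\end{theorem}

The theorem rests on~\cite{Luks,BCP}. It is stated for this definition of $\Gamma_d$ and for automorphisms in~\cite[Section~2]{Neuen}. The coset form follows by letting the wreath product $\Gamma\wr S_2$ act on the disjoint union of $\Omega$ and $\Omega'$.

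\begin{theorem}[Jordan; see~\cite{CR}]\label{thm:jordan}
For every $\kappa$ there is a $d$ such that every finite group of linear maps of a real space of dimension at most $\kappa$ has an abelian normal subgroup of index at most $d$. In particular, the group is in $\Gamma_d$.
\end{theorem}

\section{Monotone colorings}\label{sect:monotone}

Call a graph \emph{monotone} if every class is a clique or an independent set, and each class can be linearly ordered so that, for any two distinct classes $X$ and $Y$, at least one of
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad \begin{pmatrix}0&1\\1&0\end{pmatrix}
\]
is not a submatrix of $A_{XY}$. Which one is avoided may depend on the pair. Monotonicity is preserved by taking induced subgraphs, refining the coloring, and flipping. Single matrices of this kind are known from the study of pseudo-halfplanes~\cite{KP}.

\begin{lemma}\label{lem:twoclasses}
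Let $X$ and $Y$ be distinct ordered classes of a stable graph. Suppose that $A_{XY}$ avoids the second matrix above and has density in $(0,1/2]$. Then there are definable partitions of $X$ and $Y$ into intervals $X_1<\dots<X_s$ and $Y_1<\dots<Y_s$, with $s\ge2$, such that the sets $X_i\cup Y_i$ are the components of the bipartite graph between $X$ and $Y$.
\end{lemma}

\begin{proof}
Let $N(\cdot)$ denote neighborhoods in this bipartite graph. By stability, all vertices of $X$ have the same degree $a$, where $1\le a\le |Y|/2$, and all vertices of $Y$ have the same degree. If $x<x'$, then every member of $N(x)\setminus N(x')$ precedes every member of $N(x')\setminus N(x)$.

Let $x_1$ be the first vertex of $X$. Its neighbors are the first $a$ vertices of $Y$. Indeed, suppose that $y<y'$ and that $x_1$ is adjacent to $y'$ but not to $y$. Since $y$ and $y'$ have equal degrees, some later vertex is adjacent to $y$ but not to $y'$, which gives the excluded submatrix. Similarly, the neighbors of the last vertex of $X$ are the last $a$ vertices of $Y$.

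Write $x\approx x'$ if $N(x)$ meets $N(x')$. Suppose that $x\approx x_1\approx x'$ and $x<x'$. If $x\not\approx x'$, then all $a$ members of $N(x)$ precede $N(x')$, so $N(x')$ misses $N(x_1)$, a contradiction. Thus any two vertices related to $x_1$ are related to each other. This is a definable property of $x_1$, so it holds throughout $X$, and $\approx$ is an equivalence relation. The first and last vertices of $X$ are unrelated.

If $x<x'$ are unrelated, then $N(x)$ precedes $N(x')$. Hence the parts of $\approx$ are intervals, and their neighborhoods are intervals that partition $Y$ in the same order.
\end{proof}

\begin{theorem}\label{thm:monotone}
Every monotone graph is identified.
\end{theorem}

\begin{proof}
We use induction on $n$ and, for fixed $n$, downward induction on the number of classes. The case $n=1$ is trivial. By Lemma~\ref{lem:WL}(a)--(c), we may assume that the graph is stable, that its classes are independent sets, that the densities between distinct classes are at most $1/2$, and that it is connected. Lemma~\ref{lem:twoclasses} then applies to any two classes joined by an edge, possibly after reversing the order of one of them.

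Let $s\ge2$ be least such that some class $X$ has a definable partition into $s$ intervals. A class has at most one such partition, because the intervals have equal sizes. Let $Y$ be joined to $X$. The partition of $X$ given by Lemma~\ref{lem:twoclasses} has at least $s$ parts. So its part containing the first vertex of $X$ lies inside one of the $s$ intervals, and by stability each of its parts does. Therefore the neighborhoods in $Y$ of the $s$ intervals form a definable partition of $Y$ into $s$ intervals, in the same or the reverse order.

By connectivity, every class has such a partition, and every edge joins an $i$th interval to an $i$th or an $(s+1-i)$th interval. No edge leaves the union of all first and last intervals, so $s=2$.

Choose a spanning tree of the graph whose nodes are the classes and whose edges are the joined pairs. Consider the equivalence relation generated by lying in the same interval and by the edges between classes that are adjacent in the tree. It is definable and has exactly two parts, each containing one interval of each class. Lemma~\ref{lem:WL}(d) and induction complete the proof.
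\end{proof}

\section{Reducing isomorphism to quasirandom colorings}\label{sect:reduction}

Let $G$ be stable. A pair of classes $X,Y$, possibly equal, is \emph{dense} if $A_{XY}$ has density greater than $1/2$. Let $F$ be the graph obtained by flipping all dense pairs. For a class $X$, let $R_{X,r}$ be the binary $X\times X$ matrix whose 1's mark the pairs at distance at most $r$ in $F$. The \emph{test matrices} of $X$ are the symmetric matrices
\[
A_{XY}A_{XY}^{T}\quad\text{for each class }Y,\qquad R_{X,r}\quad\text{for }0\le r\le n .
\]
Note that $R_{X,r}=R_{X,n}$ for $r>n$.

Fix a positive integer $\kappa$. A graph is \emph{quasirandom} if it is stable and every eigenspace of a test matrix that has dimension at most $\kappa$ consists of constant vectors.

\begin{lemma}\label{lem:spectral}
In a quasirandom graph, every class has either one vertex or more than $\kappa$ vertices. If $A_{XY}$ has density $p$ and $R_{X,r}$ has density $\rho$, then
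\[
\|A_{XY}-pJ\|_2\le\sqrt{|X||Y|/\kappa},\qquad \|R_{X,r}-\rho J\|_2\le |X|/\sqrt\kappa .
\]
\end{lemma}

\begin{proof}
If $|X|>1$, then a test matrix of $X$ has a nonconstant eigenvector, so $|X|>\kappa$. By stability, $A_{XY}$ and $R_{X,r}$ have constant row sums and constant column sums. It therefore suffices to bound the eigenvalues of the test matrices on the vectors orthogonal to the constants. These eigenvalues have multiplicity greater than $\kappa$. The bounds follow, since $A_{XY}A_{XY}^T$ and $R_{X,r}^2$ are positive semidefinite with traces at most $|X||Y|$ and $|X|^2$.
\end{proof}

\begin{theorem}\label{thm:reduction}
For fixed $\kappa$, there is a polynomial-time algorithm that, given graphs $G$ and $G'$, either correctly reports that they are not isomorphic, or refines their colorings so that they are equivalent and $G$ is quasirandom. Each new color determines an old color, in the same way in both graphs.
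\end{theorem}

The rest of this section is the proof. We may assume that each color occurs equally often in the two graphs. Let $d$ be given by Theorem~\ref{thm:jordan}. We maintain partitions $\mathcal P$ and $\mathcal P'$ that refine the two colorings, and a $\Gamma_d$-coset $\Lambda$ from $\mathcal P$ to $\mathcal P'$, with the following invariant.
\begin{itemize}
\item The members of $\Lambda$ preserve the original colors.
\item Every isomorphism from $G$ to $G'$ maps $\mathcal P$ onto $\mathcal P'$ and induces a member of $\Lambda$.
\end{itemize}
Initially the partitions are the colorings, and $\Lambda$ has one member. If $\Lambda$ ever becomes empty, the graphs are not isomorphic. We alternate two steps.

\subsection{The refinement step}

Run the Weisfeiler--Leman algorithm on each graph, using the parts of its partition as vertex colors. Let $C_t$ and $C'_t$ be the sets of pair colors that occur after $t$ rounds. The set $C_0$ is a subset of $\mathcal P\times\mathcal P\times\{0,1,2\}$, and $\Lambda$ induces a $\Gamma_d$-coset on this product. By Theorem~\ref{thm:miller}, applied to singletons, we can keep just those members of $\Lambda$ that map $C_0$ onto $C'_0$.

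Suppose that $\Lambda$ induces a coset from $C_t$ to $C'_t$. A member of $C_{t+1}$ consists of an old color and a multiset of pairs of old colors, so it can be written as a subset of $C_t\cup(C_t\times C_t\times\{1,\dots,n\})$. By Theorem~\ref{thm:miller}, we can keep just those members that map $C_{t+1}$ onto $C'_{t+1}$. After $n^2$ rounds, we keep in the same way those that preserve the number of occurrences of each color.

Replace $\mathcal P$ and $\mathcal P'$ by the partitions into fibers, and $\Lambda$ by the coset induced on them. The invariant still holds. Both graphs are stable when colored by the new partitions, and they are equivalent when these colors are matched by any member of $\Lambda$. If $G$ is now quasirandom, we choose a member of $\Lambda$ and stop.

\subsection{The splitting step}

An \emph{index} is a triple $i=(X,j,\lambda)$, where $X$ is a class, $j$ is the class or integer that names a test matrix of $X$, and $\lambda$ is an eigenvalue of this matrix of multiplicity at most $\kappa$. Let $E_i$ be the orthogonal projection onto the eigenspace, and let $\Omega_i$ be the set of distinct columns of $E_i$. We regard the sets $\Omega_i$ as pairwise disjoint.

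A \emph{congruence} from $\Omega_i$ to $\Omega_{i'}$ is a bijection that preserves inner products. It extends to a linear isometry of the eigenspaces, so it is determined by the images of a basis. All congruences can thus be listed by trying at most $n^\kappa$ choices. Two indices, from either graph, have the same \emph{type} if their eigenvalues are equal and their sets are congruent.

A member $\varphi$ of $\Lambda$ acts on triples by $\varphi(X,j,\lambda)=(\varphi X,\varphi j,\lambda)$, where integers are left fixed. By Theorem~\ref{thm:miller}, applied to triples labeled with types, we keep those $\varphi$ that map the indices of $G$ onto the indices of $G'$ and preserve types. Extend each remaining $\varphi$ in all possible ways by congruences $\Omega_i\to\Omega_{\varphi(i)}$, one for each index $i$.

The result is a coset on $\mathcal P\cup\bigcup_i\Omega_i$. Its group is generated by one extension of each old generator, together with the congruences of each $\Omega_i$ onto itself. The kernel of its action on $\mathcal P$ is a direct product of finite linear groups of dimension at most $\kappa$. By Theorem~\ref{thm:jordan}, it is therefore a $\Gamma_d$-coset.

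For a vertex $x$ of class $X$, let $S(x)$ consist of $X$ and of column $x$ of $E_i$ for each index $i$ of $X$. Use Theorem~\ref{thm:miller} to keep the bijections that map the family of these sets for $G$ onto the family for $G'$. Put two vertices in the same part when their sets are equal, and let $\Lambda$ be the coset induced on the new parts.

An isomorphism carries test matrices to test matrices, and so it induces congruences. Hence the invariant is maintained. Since $G$ was not quasirandom, some $E_i$ has two distinct columns, and $\mathcal P$ has become strictly finer.

\subsection{Time bound}

Each step is performed at most $n$ times. It makes polynomially many calls to Theorem~\ref{thm:miller}, on sets of polynomial size and always with the same $d$. There are $O(n^2)$ indices. Eigenvalues are found exactly, by factoring the characteristic polynomials over $\mathbb Q$~\cite{LLL}. The matrix $E_i$ has entries in $\mathbb Q(\lambda)$, a field of degree at most $n$, and we compare only indices with the same $\lambda$. So the linear algebra also takes polynomial time. This proves Theorem~\ref{thm:reduction}.

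\section{Four-cycles in translate graphs}\label{sect:cycles}

Let $G$ be an intersection graph of translates of a compact convex set $K$. The translates $K+u$ and $K+v$ meet exactly when $u-v\in K-K$. Since $G$ is finite, we may replace $K-K$ by a slightly larger symmetric, strictly convex body, and then perturb the points, without changing $G$. We therefore assume that the vertices are distinct points, no three on a line, in a plane with a strictly convex norm $\|\cdot\|$, and that two of them are adjacent exactly when their distance is at most 1. Let $D(v)$ be the closed unit ball around $v$.

We use two standard facts about distinct points $o$ and $p$ of such a plane~\cite{MSW}. First, the boundaries of $D(o)$ and $D(p)$ have at most two common points. Second, the part of the boundary of $D(o)$ that lies in $D(p)$ is connected. By strict convexity this part contains no two antipodal points, so it subtends an angle less than $\pi$ at $o$.

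A point is \emph{between} two rays from $o$ if it lies in the convex cone that they span.

\begin{lemma}\label{lem:sector}
Let $o\sim p$, and let each of $q$ and $q'$ be either $p$ or a point of $D(p)$ at distance at least 1 from $o$. Then every point of $D(o)$ between the rays $oq$ and $oq'$ lies in $D(p)$.
\end{lemma}

\begin{proof}
The convex set $D(p)$ contains $o$ and the two points where the rays meet the boundary of $D(o)$. It therefore contains the shorter arc between these points, and hence the sector.
\end{proof}

For the Euclidean norm, part (a) of the next lemma appears in~\cite{AZ}.

\begin{lemma}\label{lem:C4}
\begin{enumerate}
\item[(a)] The two diagonals of an induced four-cycle cross, so the cycle bounds a convex quadrilateral.
\item[(b)] Let $xyy'x'$ and $xzz'x'$ be induced four-cycles, where $y$ and $z$ are distinct and nonadjacent. Then the cycles lie on opposite sides of the line $xx'$.
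\end{enumerate}
\end{lemma}

\begin{proof}
Let $opqw$ be an induced four-cycle. If $p$ and $w$ lie on the same side of the line $oq$, we may assume that $w$ is between the rays $op$ and $oq$. Lemma~\ref{lem:sector} then gives $w\sim p$, a contradiction. So the line through each diagonal separates the ends of the other, which proves (a).

If (b) fails, we may assume that $y$ is between the rays $xx'$ and $xz$. By (a), the ray $xz'$ divides this cone in two. By Lemma~\ref{lem:sector}, one part of the corresponding sector of $D(x)$ lies in $D(x')$ and the other lies in $D(z)$. So $y\sim x'$ or $y\sim z$, a contradiction.
\end{proof}

Let $X$ and $Y$ be disjoint cliques, and let $x,x'\in X$. A \emph{witness pair} for $x,x'$ consists of a vertex $y\in Y$ adjacent to $x$ but not to $x'$, and a vertex $y'\in Y$ adjacent to $x'$ but not to $x$. Every witness pair gives an induced four-cycle $xyy'x'$. So if one exists, then all vertices of $Y$ that are adjacent to exactly one of $x$ and $x'$ lie on the same side of the line $xx'$. Write $x\to_Y x'$ if a witness pair exists and lies to the left of this line, directed from $x$ to $x'$. For every witness pair,
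\begin{equation}\label{eq:dual}
x\to_Y x'\quad\Longleftrightarrow\quad y'\to_X y,
\end{equation}
since both sides say that $x,x',y',y$ are in counterclockwise order.

\begin{lemma}\label{lem:separated}
If a line strictly separates the cliques $X$ and $Y$, then $\to_Y$ and $\to_X$ are acyclic, and $A_{XY}$ can be ordered so that it has no $2\times2$ identity submatrix.
\end{lemma}

\begin{proof}
Let the line $L$ be horizontal, with $X$ above it. When $D(x)$ meets $L$, let $\ell(x)$ be the leftmost common point. Suppose that $x'\to_Y x$, and let $y,y'$ be a witness pair for $x,x'$. Let the edges $xy$ and $x'y'$ cross $L$ at $s$ and $s'$. By the orientation of the quadrilateral, $s$ is to the left of $s'$, and the diagonal $xy'$ crosses $L$ between them.

Since $s\in D(x)$, the point $y$ is between the rays from $x$ through $\ell(x)$ and through $y'$. As $y\notin D(x')$, Lemma~\ref{lem:sector} shows that $\ell(x)\notin D(x')$. But $\ell(x)$ is to the left of $s'\in D(x')$, so it is to the left of $\ell(x')$. Hence $\to_Y$ is acyclic, and by symmetry so is $\to_X$. By~\eqref{eq:dual}, any linear extensions of the two relations give the required ordering.
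\end{proof}

\begin{lemma}\label{lem:cap}
Let $X$ and $Y$ be disjoint cliques such that every vertex of each has a nonneighbor in the other. If some further vertex $z$ is adjacent to all of $X$ and to none of $Y$, then a line strictly separates $X$ and $Y$.
\end{lemma}

\begin{proof}
A point in the convex hull of a clique is within distance 1 of all its vertices. So neither clique has a vertex in the hull of the other. If the hulls meet, then a segment $xx'$ of $X$ crosses a segment $yy'$ of $Y$. The set $D(z)$ contains $x$ and $x'$ but not $y$ or $y'$, so the line $yy'$ meets it in a chord that lies inside the segment $yy'$. One of $x,x'$, say $x$, is on the other side of this line from $z$. It lies in the convex hull of the shorter arc cut off by the chord.

For every $y''\in Y$, the set $D(y'')$ contains $y$ and $y'$, hence the chord, and hence this arc. So $x$ is adjacent to all of $Y$, a contradiction.
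\end{proof}

\section{Unit disk graphs and translate graphs}\label{sect:translate}

We now prove our main theorem. The algorithm is robust in the sense of~\cite{RS}: it needs no promise about its input.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given two colored graphs, outputs an isomorphism between them, or correctly reports that none exists, or correctly reports that neither is a translate graph. In particular, isomorphism of unit disk graphs is decidable in polynomial time.
\end{theorem}

Fix $\eps=10^{-70}$ and $\kappa=10^{320}$. Theorem~\ref{thm:main} will follow from Theorem~\ref{thm:reduction} and the next statement.

\begin{theorem}\label{thm:structure}
A connected quasirandom translate graph that has a class with one vertex is identified.
\end{theorem}

Let $G$ be such a graph, placed in the plane as in Section~\ref{sect:cycles}. As before, $F$ is the result of flipping its dense pairs. Adjacency refers to $G$ unless $F$ is mentioned.

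\subsection{The flipped graph is sparse}

A set of diameter at most $R$ in a normed plane can be partitioned into at most $(1+4R/\eta)^2$ sets of diameter at most $\eta$. To see this, take a maximal subset with pairwise distances greater than $\eta/2$, and compare areas.

\begin{lemma}\label{lem:sparse}
Every class has diameter at most 2 in the plane and forms a dense pair with itself. If a class $Y$ has more than one vertex, then every vertex of $G$ is equal or $F$-adjacent to at most $\eps|Y|$ vertices of $Y$.
\end{lemma}

\begin{proof}
Suppose that a class $X$ has diameter at most 4. Then it contains a clique $S$ with $|S|\ge|X|/289$. If $p$ is the density of $A_{XX}$, then Lemma~\ref{lem:spectral} gives $(1-p)|S|^2\le|S||X|/\sqrt\kappa$. So $1-p\le289/\sqrt\kappa$. In particular, any two closed neighborhoods of vertices of $X$ meet, and $X$ has diameter at most 2. If another class is joined to $X$ by an edge, then by stability each of its vertices has a neighbor in $X$, so it has diameter at most 4. Starting from the class with one vertex and using connectivity, we obtain these conclusions for all classes. Since $|Y|>\kappa$, this also proves the last assertion for the vertices of $Y$.

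Now let $X\ne Y$, and let $p$ be the density of $A=A_{XY}$. By stability, it suffices to show that $\min(p,1-p)\le\eps$. If $|X|=1$, then $p$ is 0 or 1. Otherwise, choose cliques that contain at least $1/81$ of $X$ and of $Y$. Sweep a line in a generic direction until it has passed half of one of them. This gives two cliques that are separated by a line and contain at least $1/162$ of their classes. Order them as in Lemma~\ref{lem:separated}, and divide them into intervals $X_1<X_2$ and $Y_1<Y_2$, each containing at least $1/400$ of its class. Then
\[
\sum_{x\in X_1,\ x'\in X_2}\ \sum_{y\in Y_1,\ y'\in Y_2} A(x,y)\,A(x',y')\,(1-A(x,y'))\,(1-A(x',y))=0 .
\]
Replace the four occurrences of $A$ by $p$, one at a time. When the two variables that do not appear in a factor are fixed, the remaining factors form a function of its row times a function of its column, both with values in $[0,1]$. By Lemma~\ref{lem:spectral}, each replacement therefore changes the sum by at most $|X|^2|Y|^2/\sqrt\kappa$. Hence $p^2(1-p)^2\le4\cdot400^4/\sqrt\kappa$, which gives the claim.
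\end{proof}

A \emph{link} is an unordered pair of classes, possibly equal, that is joined by an edge of $F$. The links are the edges and loops of the \emph{link graph}, whose nodes are the classes. A class with one vertex has no links. A class with no loop is a clique. By stability, the edges of $F$ in a link are regular on each side.

Two vertex sets are \emph{apart} if they are disjoint and no edge of $F$ joins them. A vertex of one is then adjacent to a vertex of the other exactly when their classes form a dense pair.

A \emph{pattern} is a tree with at least one edge whose nodes are labeled by classes, so that adjacent nodes have linked labels. A \emph{copy} of it maps each node to a vertex of its class and each edge to an edge of $F$; it need not be injective. To choose a \emph{random copy}, map a root to a uniformly random vertex of its class, and each child to a uniformly random $F$-neighbor, in its class, of the image of its parent. By regularity, the image of every node is uniform in its class. So by Lemma~\ref{lem:sparse}, a random copy of a pattern with $t$ nodes is apart from any given $s$ vertices with probability at least $1-st\eps$.

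\subsection{Straight and twisted links}

A link $XY$ is \emph{twisted} if there are disjoint cliques $X_0\subseteq X$ and $Y_0\subseteq Y$ for which $\to_{Y_0}$ or $\to_{X_0}$ has a directed triangle. Otherwise it is \emph{straight}.

\begin{lemma}\label{lem:twisted}
Let $XY$ be a twisted link, and let $Z$ be a class with more than one vertex. Then $Z,X$ is a dense pair if and only if $Z,Y$ is. In particular, $X,Y$ is a dense pair.
\end{lemma}

\begin{proof}
By symmetry, let $X_0$ be a directed triangle, and let $Y_0$ consist of one witness pair for each of its arcs. Choose $z\in Z$ apart from these at most nine vertices. If the claim fails, then $z$ is adjacent to all of one clique and to none of the other. By Lemmas~\ref{lem:cap} and~\ref{lem:separated}, $\to_{Y_0}$ is acyclic, a contradiction. For the last statement, take $Z=X$.
\end{proof}

\begin{lemma}\label{lem:three}
If the link graph has a closed walk of length three through $X$, possibly using loops, then every link $XY$ is twisted.
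\end{lemma}

\begin{proof}
Let the walk be $X,U,W,X$. Form a pattern from a path $x,a,b,x^*$ with these labels. For each of the three labels $U,W,Y$, attach one leaf with that label to $x$ and another to $x^*$. The pattern has ten nodes. We first show that any two of $X,U,W,Y$ form a dense pair.

Let $\eta=1/200$, and partition each class into at most $1601^2$ cells of diameter at most $\eta$. Two independent random copies put all corresponding nodes in the same cells with probability at least $1601^{-20}>100\eps$. So there are two such copies that are apart. We identify each node $v$ with its image in the first copy, and write $v'$ for its image in the second.

The boundaries of $D(v)$ and $D(v')$ meet in two points, which are symmetric about the midpoint of $vv'$. Write them as $v+t_v$ and $v'-t_v$, where $\|t_v\|=1$. Let $u$ be a neighbor of $v$ in the pattern. The pairs $uv$ and $u'v'$ are edges of $F$, while $uv'$ and $u'v$ are not. So one of $u,u'$ lies in $D(v)\setminus D(v')$ and the other lies in $D(v')\setminus D(v)$.

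Project the segment $uu'$ radially from $v$ onto the boundary of $D(v)$. The segment meets this boundary and has length at most $\eta$, so no point moves more than $\eta$. Since $D(v')$ is convex and contains $v$, one end projects outside $D(v')$ and the other inside. Hence some point of the segment projects to $v+t_v$ or to $v'-t_v$. It follows that $u-v$ is within $3\eta$ of $t_v$ or $-t_v$.

Thus the vectors of two pattern edges with a common node agree up to sign, with error at most $6\eta$. Every edge vector is then within $15\eta$ of $t_a$ or $-t_a$. Use these signs to assign integers $h(v)$ to the nodes, differing by 1 along each edge. Paths in the pattern have at most five edges, so for any two nodes $u$ and $v$,
\[
\|(u-v')-(h(u)-h(v))\,t_a\|\le76\eta<1/2 .
\]
Since the copies are apart, the labels of $u$ and $v$ form a dense pair if $h(u)=h(v)$, and do not if $|h(u)-h(v)|\ge2$.

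Nodes with the same label therefore differ by at most 1. As $h(x^*)-h(x)$ is odd, we may assume that $h(x)=0$ and $h(x^*)=1$. Let $z$ and $z^*$ be the leaves at $x$ and $x^*$ for a label $Z\in\{U,W,Y\}$. Then $h(z)\in\{-1,1\}$ and $h(z^*)\in\{0,2\}$, and we cannot have both $-1$ and $2$. So $h(z)=h(x^*)$ or $h(z^*)=h(x)$, and $Z,X$ is a dense pair. This in turn forces $h(z^*)=0$. Each of the four labels thus occurs at a node with $h=0$, and all their pairs are dense.

Now take three copies that are pairwise apart. In copy $i$, let $e_i=x_iy_i$ and $e_i^*=x_i^*y_i^*$ be the edges from $x$ and $x^*$ to the leaves for $Y$. Two edges of $F$ from different copies are the diagonals of an induced four-cycle of $G$, so they cross. The path from $x_j$ to $x_j^*$ has three edges, so for $i\ne j$ its ends lie on opposite sides of the line through $e_i$.

The sets $X_0=\{x_1,x_2,x_3\}$ and $Y_0=\{y_1,y_2,y_3\}$ are disjoint cliques, and $\to_{Y_0}$ is a tournament on $X_0$. We have $x_i\to_{Y_0}x_j$ exactly when $x_j$ is to the right of the line from $x_i$ to $y_i$. If the tournament is transitive, with middle vertex $x_j$, replace $e_j$ by $e_j^*$. This reverses the two arcs at that vertex. In either case we obtain a directed triangle.
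\end{proof}

Let $XY$ be a straight link. By Lemma~\ref{lem:three}, neither $X$ nor any neighbor of $X$ in the link graph has a loop, so all these classes are cliques. Call two vertices of $X$ \emph{$Y$-twins} if they have the same neighbors in $Y$. A set of $Y$-twins has a common $F$-neighbor, so it has at most $\eps|X|$ members. Two vertices that are not $Y$-twins have a witness pair, since their degrees in $Y$ are equal. By~\eqref{eq:dual}, replacing a vertex by a $Y$-twin does not change $\to_Y$. As there is no directed triangle, $\to_Y$ linearly orders the maximal sets of $Y$-twins.

\begin{lemma}\label{lem:straight}
Let $XY$ be a straight link, and let $XZ$ be another link. On the pairs of vertices of $X$ that have witness pairs in both $Y$ and $Z$, the relations $\to_Y$ and $\to_Z$ either always agree or always disagree. Moreover, $XZ$ is straight.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:three}, $YZ$ is not a link. So $G$ has either all edges or no edges between $Y$ and $Z$. In the first case $Y\cup Z$ is a clique, and both relations are contained in $\to_{Y\cup Z}$. In the second case they disagree, by Lemma~\ref{lem:C4}(b).

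Suppose that $\to_Z$ has a directed triangle $X_0$, and let $Z_0$ consist of a witness pair for each arc. By Lemma~\ref{lem:twisted}, the pair $X,Z$ is dense. By the first assertion, the vertices of $X_0$ are $Y$-twins, since otherwise the linear order of the sets of $Y$-twins would have a cycle. A random choice gives an edge $xz$ of $F$, with $x\in X$ and $z\in Z$, that is apart from $X_0\cup Z_0$ and such that $x$ is not a $Y$-twin of the vertices of $X_0$.

The vertex $z$ is adjacent to all of $X_0$ but not to $x$. So both $\to_Y$ and $\to_Z$ compare $x$ with each vertex of $X_0$. The three comparisons under $\to_Y$ have the same outcome, hence so do those under $\to_Z$. This means that $X_0$ lies on one side of the line $xz$. Each vertex of $Z_0$ has a nonneighbor in $X_0$, and this nonedge crosses $xz$ by Lemma~\ref{lem:C4}(a). So $Z_0$ lies on the other side, which contradicts Lemma~\ref{lem:separated}.

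Thus $\to_Z$ linearly orders the maximal sets of $Z$-twins in $X$. Number the vertices of $X$ by a linear extension of it. If $z'\to_X z$, then by~\eqref{eq:dual} and the equality of degrees, the sum of the numbers of the neighbors of $z$ in $X$ is less than that for $z'$. So $\to_X$ is acyclic on $Z$, and $XZ$ is straight.
\end{proof}

A \emph{system} is the union of the classes in a component of the link graph. Every component of $F$ lies in one system. By Lemma~\ref{lem:straight}, the links of a system are all straight or all twisted, and we name the system accordingly. A system with no links is straight.

\subsection{Straight systems}

\begin{lemma}\label{lem:straightsystem}
Every component of $F$ in a straight system is identified.
\end{lemma}

\begin{proof}
The classes of the system are cliques. If there are no links, the components are single vertices. Otherwise, for each class $X$, fix a link $XY_0$. For every link $XY$, reverse $\to_Y$ if necessary so that it agrees with $\to_{Y_0}$.

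Any two of the resulting relations, for $Y$ and $Z$, agree with each other. Indeed, sets of twins have at most $\eps|X|$ members, so some pair of vertices is compared by the relations for all three of $Y_0$, $Y$ and $Z$. The relations agree on this pair, and Lemma~\ref{lem:straight} applies.

Each relation assigns a rank to each vertex of $X$, with equal ranks for twins. Order $X$ by the sum of these ranks, breaking ties arbitrarily. For every link $XY$, this order extends $\to_Y$ or its reverse. By~\eqref{eq:dual}, the matrix $A_{XY}$ of each link then avoids one of the two $2\times2$ permutation matrices. The matrices of the other pairs are constant. So the system induces a monotone subgraph of $G$, and its components in $F$ are monotone as well. Theorem~\ref{thm:monotone} applies.
\end{proof}

\subsection{Twisted systems}

Let $W$ be a twisted system. By Lemma~\ref{lem:twisted} and connectivity, any two of its classes form a dense pair, so $F[W]$ is the complement of $G[W]$. Lemma~\ref{lem:C4}(a) gives the following property, which is used in~\cite{AZ} to find forbidden subgraphs:
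\begin{itemize}
\item[($*$)] If an edge $g$ and a path of $F[W]$ are apart, then every edge of the path crosses $g$. So the vertices of the path alternate between the two sides of the line through $g$.
\end{itemize}
The last step of the next proof follows Gowers's argument for products in quasirandom groups~\cite{Gowers}.

\begin{lemma}\label{lem:disconnected}
The graph $F[W]$ is disconnected.
\end{lemma}

\begin{proof}
Fix a link $XY$ of $W$. Let $g=(u,v)$ be a uniformly random $F$-adjacent pair in $X\times Y$. For $w\in W$, let $s_g(w)=1$ if $w$ is strictly to the left of the line from $u$ to $v$, and let $s_g(w)=-1$ otherwise. Define
\[
\delta(w,w')=\min_{\sigma=\pm1}\ \Pr_g\,[\,s_g(w)\ne\sigma s_g(w')\,].
\]
This function satisfies the triangle inequality. By ($*$), if a path of $F$ joins $w$ to $w'$, then $\delta(w,w')$ is at most the probability that $g$ is not apart from the path.

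We claim that $\delta(x,x')>1/5$ for some $x,x'\in X$. Suppose otherwise. Fix $x_0\in X$ and put $\beta(g)=s_g(x_0)$. Then each $x\in X$ has a sign $\alpha(x)$ such that $s_g(x)=\alpha(x)\beta(g)$ with probability at least $4/5$. Choose $g=(u,v)$ and $g'=(u',v')$ independently. If they are apart, they cross, and so $s_g(u')=-s_{g'}(u)$. With probability at least $3/5-4\eps$, we therefore have $\alpha(u')\beta(g)=-\alpha(u)\beta(g')$, that is,
\[
\alpha(u)\beta(g)=-\alpha(u')\beta(g').
\]
But two independent, identically distributed signs differ with probability at most $1/2$. This proves the claim.

Let $\rho_r$ be the density of $R_{X,r}$. Let $\Delta_r$ be the maximum of $\delta(x,w)$ over all $x\in X$ and $w\in W$ at distance at most $r$ in $F$. Then $\Delta_0=0$, and
\[
\Delta_{r+1}\le\Delta_r+4\eps,\qquad \Delta_r\le\rho_{r+2}.
\]
The first inequality holds because $g$ is apart from any given edge with probability at least $1-4\eps$. For the second, if $g$ is not apart from a path of length at most $r$ that starts at $x$, then $u$ is within distance $r+2$ of $x$ in $F$. This has probability $\rho_{r+2}$, by stability.

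Suppose that $F[W]$ is connected. By the claim, there is a least $r$ with $\Delta_r\ge1/20$. Then $\rho=\rho_{r+2}\ge1/20$, and $\Delta_{r+2}<1/20+12\eps<1/15$. Write $R_{X,r+2}=\rho J+M$. Since $MJ=JM=0$,
\[
R_{X,r+2}^3=\rho^3|X|^2J+M^3 .
\]
The columns of $M$ have Euclidean length at most $\sqrt{|X|}$. So by Lemma~\ref{lem:spectral}, each entry of $M^3$ has absolute value at most $|X|\,\|M\|_2\le|X|^2/\sqrt\kappa<\rho^3|X|^2$. All entries of $R_{X,r+2}^3$ are therefore positive. It follows that $\delta(x,x')\le3\Delta_{r+2}<1/5$ for all $x,x'\in X$, contrary to the claim.
\end{proof}

\begin{lemma}\label{lem:twistedsystem}
Every component of $F$ in a twisted system is identified.
\end{lemma}

\begin{proof}
Let $H$ be a component of $F[W]$. Every vertex of $W$ has an $F$-neighbor, so by Lemma~\ref{lem:disconnected} there is an edge $g$ in another component. By ($*$), every edge of $H$ crosses $g$. So $H$ is bipartite, and its two sides are cliques of $G$ that are separated by the line through $g$. By Lemma~\ref{lem:separated}, $H$ becomes monotone when its coloring is refined by the two sides. Since $H$ is connected, two vertices are on the same side exactly when a walk of even length joins them, and this is definable in $H$. Now apply Theorem~\ref{thm:monotone} and Lemma~\ref{lem:WL}(d).
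\end{proof}

By Lemmas~\ref{lem:straightsystem} and~\ref{lem:twistedsystem}, all components of $F$ are identified. Theorem~\ref{thm:structure} follows by Lemma~\ref{lem:WL}(b) and (c).

\subsection{The isomorphism test}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first describe a test that accepts every isomorphic pair $G,G'$, and that accepts only isomorphic pairs when $G$ is a translate graph.

Suppose that both graphs are connected. Fix a vertex $v$ of $G$. For each vertex $v'$ of $G'$ of the same color, give $v$ and $v'$ a new color and apply Theorem~\ref{thm:reduction}. Accept if some call returns refined colorings. If the graphs are isomorphic, some call does. Conversely, if a call does and $G$ is a translate graph, then the refined graphs are equivalent, and Theorem~\ref{thm:structure} shows that they are isomorphic. For general graphs, apply this test to all pairs of components, and accept if the accepted pairs contain a perfect matching between the components of $G$ and those of $G'$.

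If the test rejects, there is no isomorphism. If it accepts, take the vertices of $G$ one at a time. For each, look for a vertex of $G'$ of the same color such that the test still accepts after the two are given a new color. When $G$ is a translate graph, this succeeds and produces an isomorphism, which we can verify. If it fails, then $G$ is not a translate graph, and we repeat the procedure with the graphs exchanged. If that fails too, neither is a translate graph. Theorem~\ref{thm:reduction} is used polynomially many times.
\end{proof}

\section{Isomorphism of unit ball graphs and disk graphs}\label{sect:hard}

Two binary matrices are isomorphic if they differ by permutations of the rows and of the columns. Testing this is GI-complete, as the vertex--edge incidence matrices of graphs show. By appending rows and columns of 1's to both inputs, we may assume that every row and column has at least three 1's and that the matrices are not square. We may also assume that the two inputs have the same dimensions. We view such a matrix $M$ as a bipartite graph with sides $U$ and $W$ and edge set $E$, and we put $m=|E|$.

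\begin{theorem}\label{thm:balls}
Isomorphism of unit ball graphs is GI-complete.
\end{theorem}

\begin{proof}
Form a graph on $U\cup E\cup W$ by making each of the three sets a clique and joining each $e\in E$ to its two ends. The members of $E$ have degree $m+1$, and all other vertices have smaller degree. So this graph determines $E$ and the bipartite graph. Since $M$ is not square, it determines $M$ among the matrices of the same dimensions.

Number the rows and the columns. For a small $t>0$, place row $i$, edge $(i,j)$ and column $j$ at
\[
\bigl(2ti,\ 0,\ -1+t^2(i^2+\tfrac12)\bigr),\qquad
\bigl(ti,\ tj,\ \tfrac12t^2(i^2-j^2)\bigr),\qquad
\bigl(0,\ 2tj,\ 1-t^2(j^2+\tfrac12)\bigr).
\]
The squared distance from edge $(i,j)$ to row $i'$ is $1+t^2(2(i-i')^2-1)+O(t^4)$, and to column $j'$ it is $1+t^2(2(j-j')^2-1)+O(t^4)$. As $t\to0$, distances within each of the three sets tend to 0, and distances between $U$ and $W$ tend to 2. So for small $t$, the balls of diameter 1 around these points represent the graph.
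\end{proof}

For disks, we turn each edge into a long path that crosses a large clique many times. The paths start grouped by rows and end grouped by columns. They change places one at a time, in a way that the graph does not reveal.

\begin{theorem}\label{thm:disks}
Isomorphism of disk graphs is GI-complete.
\end{theorem}

\begin{proof}
Replace each edge $uw$, with $u\in U$ and $w\in W$, by a path
\[
u,\ b_0,\ t_0,\ b'_1,\ s'_1,\ s_1,\ b_1,\ t_1,\ b'_2,\ \dots,\ s'_m,\ s_m,\ b_m,\ t_m,\ b'_{m+1},\ w .
\]
The vertices $t_k$ are \emph{top} vertices. The vertices $b_k$ and $b'_k$ are \emph{big} vertices of level $k$, and $s_k$ and $s'_k$ are \emph{small} vertices of level $k$. The members of $U$ and $W$ are small vertices of levels $0$ and $m+1$, respectively. Make all big vertices a clique, and join every small vertex to all big vertices of higher level. Call the result $G(M)$. It can be built in polynomial time, and isomorphic matrices give isomorphic graphs.

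Conversely, $M$ can be recovered from $G(M)$. The top vertices are those of degree two, and the big vertices are their neighbors. The number of small neighbors of a big vertex of level $k$ is one more than the number of small vertices of level less than $k$, and this determines $k$. The level of a small vertex is the least level of a big neighbor. We can therefore remove the added edges and read off $M$.

It remains to represent $G(M)$ by disks. Let $d_k=10(k+1)$, and let $L_k$ be the horizontal line at height $-d_k$. For $0<p<1$, let $B_k(p)$ be the disk whose diameter is the segment from $(p,0)$ to $(p,-d_k)$. All these disks contain $(1/2,-5)$. The box
\[
Q_k=[-1,2]\times[-d_k-1,-d_k+1]
\]
misses $B_j(p)$ for $j<k$. It lies inside $B_j(p)$ for $j>k$, because $B_j(p)$ then contains the disk of radius 5 around $(p,-d_k)$. The small vertices of level $k$ will be represented inside $Q_k$. So their intersections with big and small disks of other levels will be correct.

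Choose distinct numbers $P_v\in(0,1)$ for $v\in U\cup W$. Represent $u\in U$ by a disk around $(P_u,-d_0)$, and $w\in W$ by a disk around $(P_w,-d_{m+1})$. Take these disks so small that they are pairwise disjoint, that $B_0(P_u)$ meets no disk of $U$ other than that of $u$, and that $B_{m+1}(P_w)$ meets no disk of $W$ other than that of $w$.

Number the edges $1,\dots,m$. For each edge $e=uw$, choose $\alpha_e$ close to $P_u$ and $\beta_e$ close to $P_w$, with all $2m$ numbers distinct. For a small $\eta>0$ and $0\le k\le m$, put
\[
p_{k,e}=\begin{cases}\alpha_e+k\eta&\text{if }k<e,\\ \beta_e+k\eta&\text{if }k\ge e.\end{cases}
\]
When $\eta$ is small, any two of these numbers differ by at least $\eta$. Represent the path of $e$ as follows.
\begin{itemize}
\item The vertices $b_k$ and $b'_{k+1}$ are $B_k(p_{k,e})$ and $B_{k+1}(p_{k,e})$.
\item The vertex $t_k$ is the disk of radius $\eta/3$ that touches the horizontal axis from above at $p_{k,e}$.
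\item The vertices $s'_k$ and $s_k$ are the disks of diameter $|p_{k,e}-p_{k-1,e}|$ that touch $L_k$ from below at the abscissas $p_{k-1,e}$ and $p_{k,e}$. They touch each other.
\end{itemize}
Two disks that touch a line from opposite sides meet exactly when they touch it at the same point. So each top disk meets exactly its two big neighbors, and for $1\le k\le m$ each small disk of level $k$ meets exactly the required big disk of level $k$. The same holds at levels $0$ and $m+1$, provided that $\alpha_e$ and $\beta_e$ were chosen close enough and $\eta$ is small. The top disks are pairwise disjoint.

Finally, fix $1\le k\le m$ and let $\eta\to0$. For $e\ne k$, the two small disks of level $k$ on the path of $e$ shrink to one point of $L_k$, and these points are distinct. For $e=k$, they converge to two disks that meet $L_k$ only at the abscissas $\alpha_k$ and $\beta_k$, and so avoid those points. For small $\eta$, the small disks of level $k$ on different paths are therefore disjoint. Thus the disks represent $G(M)$.
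\end{proof}

A representation by balls remains one when the centers are placed in a space of higher dimension. Theorems~\ref{thm:main}, \ref{thm:balls} and~\ref{thm:disks}, together with~\cite{LB}, therefore cover every dimension. Isomorphism of intersection graphs of balls in $\mathbb R^d$ is polynomial for $d=1$ and GI-complete for $d\ge2$. For balls of equal radius, it is polynomial for $d\le2$ and GI-complete for $d\ge3$.

\begin{thebibliography}{99}
\small
\bibitem{AZ} A. Atminas and V. Zamaraev. On forbidden induced subgraphs for unit disk graphs. \emph{Discrete Comput. Geom.} 60, 2018. arXiv:1602.08148.
\bibitem{Babai} L. Babai. Graph isomorphism in quasipolynomial time. \emph{Proc. STOC}, 2016.
\bibitem{BCP} L. Babai, P. J. Cameron and P. P. P\'alfy. On the orders of primitive groups with restricted nonabelian composition factors. \emph{J. Algebra} 79, 1982.
\bibitem{BGM} L. Babai, D. Yu. Grigoryev and D. M. Mount. Isomorphism of graphs with bounded eigenvalue multiplicity. \emph{Proc. STOC}, 1982.
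\bibitem{BK} H. Breu and D. G. Kirkpatrick. Unit disk graph recognition is NP-hard. \emph{Comput. Geom.} 9, 1998.
\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica} 12, 1992.
\bibitem{CCJ} B. N. Clark, C. J. Colbourn and D. S. Johnson. Unit disk graphs. \emph{Discrete Math.} 86, 1990.
\bibitem{Curtis} A. R. Curtis, M. C. Lin, R. M. McConnell, Y. Nussbaum, F. J. Soulignac, J. P. Spinrad and J. L. Szwarcfiter. Isomorphism of graph classes related to the circular-ones property. \emph{Discrete Math. Theor. Comput. Sci.} 15(1), 2013. arXiv:1203.4822.
\bibitem{CR} C. W. Curtis and I. Reiner. \emph{Representation Theory of Finite Groups and Associative Algebras}. Interscience, 1962.
\bibitem{Gowers} W. T. Gowers. Quasirandom groups. \emph{Combin. Probab. Comput.} 17, 2008.
\bibitem{GN} M. Grohe and D. Neuen. Canonisation and definability for graphs of bounded rank width. \emph{Proc. LICS}, 2019.
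\bibitem{Hella} L. Hella. Logical hierarchies in PTIME. \emph{Inform. and Comput.} 129, 1996.
\bibitem{KP} B. Keszegh and D. P\'alv\"olgyi. An abstract approach to polychromatic coloring: shallow hitting sets in ABA-free hypergraphs and pseudohalfplanes. \emph{J. Comput. Geom.} 10, 2019.
\bibitem{Krawczyk} T. Krawczyk. On the structure of normalized models of circular-arc graphs -- Hsu's approach revisited. arXiv:2411.13374, 2024.
\bibitem{LLL} A. K. Lenstra, H. W. Lenstra and L. Lov\'asz. Factoring polynomials with rational coefficients. \emph{Math. Ann.} 261, 1982.
\bibitem{LB} G. S. Lueker and K. S. Booth. A linear time algorithm for deciding interval graph isomorphism. \emph{J. ACM} 26, 1979.
\bibitem{Luks} E. M. Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. \emph{J. Comput. System Sci.} 25, 1982.
\bibitem{MSW} H. Martini, K. J. Swanepoel and G. Wei\ss. The geometry of Minkowski spaces -- a survey. Part I. \emph{Expo. Math.} 19, 2001.
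\bibitem{Miller} G. L. Miller. Isomorphism of graphs which are pairwise $k$-separable. \emph{Inform. and Control} 56, 1983.
\bibitem{Neuen} D. Neuen. Graph isomorphism for unit square graphs. \emph{Proc. ESA}, 2016. arXiv:1602.08371.
\bibitem{RS} V. Raghavan and J. Spinrad. Robust algorithms for restricted domains. \emph{J. Algorithms} 48, 2003.
\bibitem{Uehara} R. Uehara. The graph isomorphism problem on geometric graphs. \emph{Discrete Math. Theor. Comput. Sci.} 16(2), 2014.
\end{thebibliography}

\end{document}
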